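\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\bfv}{\mathbf v}
\newcommand{\bfx}{\mathbf x}
\newcommand{\bfy}{\mathbf y}
\newcommand{\bxi}{\boldsymbol\xi}
\newcommand{\e}{\epsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fj}{\mathfrak j}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
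\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Instability of the Ball for the Euler-Poisson System]{On the Nonlinear Instability of a Self-Gravitating Incompressible Fluid Ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study a body of inviscid, incompressible, and irrotational fluid in three space dimensions, surrounded by vacuum and held together by its own gravity, without surface tension. The ball at rest minimizes the energy and is linearly stable. We prove that it is nonlinearly unstable, however smooth the perturbations are required to be. There is a fixed index $s_0$ such that, for every $s\geq s_0$, certain smooth data of size $\e$ in $H^s$ produce a free surface of size $\e^{-s}$ in $H^{s_0}$ within a time $C\e^{-2}\log(1/\e)$. Hence the $\e^{-2}$ stability theorem known for the planar problem has no global-in-time counterpart in three dimensions, even with an arbitrary loss of derivatives. The instability is driven by the Stokes drift of an explicit oscillation of degree four. This drift has saddle points, and a short wave placed at one of them is carried from frequency $N$ to an arbitrarily high power of $N$.
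\end{abstract}

\maketitle

\section{Introduction}

We consider a bounded body of inviscid, incompressible, and irrotational fluid in $\R^3$. It is surrounded by vacuum, has no surface tension, and moves under its own gravity. The domain $\Omega(t)$, whose boundary moves with the fluid, the velocity $\bfv$, and the pressure $P$ satisfy the Euler-Poisson system
\begin{equation}\label{EP}
\begin{cases}
\bfv_t+(\bfv\cdot\nabla)\bfv=-\nabla P-\nabla U&\text{in }\Omega(t),\\
\dv\bfv=0,\quad\operatorname{curl}\bfv=0&\text{in }\Omega(t),\\
P=0&\text{on }\partial\Omega(t),
\end{cases}
\qquad U(t,\bfx)=-\frac3{4\pi}\int_{\Omega(t)}\frac{d\bfy}{|\bfx-\bfy|}.
\end{equation}
The Taylor sign condition holds for every solution, because $\Delta P=-3-|\nabla\bfv|^2<0$. The unit ball at rest is an equilibrium. It minimizes the energy among bodies of the same volume, and Kelvin \cite{Kel} found that its small oscillations of degree $l\geq2$ have the real frequencies
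\[
\omega_l=\Big(\frac{2l(l-1)}{2l+1}\Big)^{1/2}.
\]

For the planar version of \eqref{EP}, Bieri, Miao, Shahshahani, and Wu \cite{BMSW} proved that a smooth perturbation of the disc of size $\e$ remains of size $\e$ for a time $c\e^{-2}$. They left the global problem open, noting that dispersion is of no help for a bounded body. The aim of this paper is to show that in three dimensions global stability is false. It fails even if the data are measured with arbitrarily many more derivatives than the solution.

We first reduce \eqref{EP} to the sphere. Write $\bfx=rx$ with $x\in\Sp$, and let $h=(r^3-1)/3$, so that Lebesgue measure is $dh\,dx$. Suppose that
\[
\partial\Omega(t)=\{r=R(t,x)\}=\{h=\zeta(t,x)\},\qquad\bfv=\nabla\Phi,
\]
and let $\psi(t,x)$ be the boundary value of the harmonic function $\Phi$. In the coordinates $(h,x)$ the velocity has components $v^h=r^4\partial_h\Phi$ and $v^x=r^{-2}\nabla_x\Phi$. On the boundary we set
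\[
B=\partial_h\Phi,\qquad V=v^x,\qquad G(\zeta)\psi=v^h-V\cdot\nabla\zeta.
\]
Thus $G(\zeta)$ is the Dirichlet-Neumann operator, and $V$ is the vector field on $\Sp$ that moves the surface particles. Let $\Pi$ subtract the mean over $\Sp$. We fix the volume and the additive constant in $\Phi$ by requiring $\zeta$ and $\psi$ to have mean zero. By Bernoulli's law, \eqref{EP} is then equivalent to the following equation for $u=(\zeta,\psi)$:
\begin{equation}\label{F}
u_t=F(u),\qquad F(u)=\Big(G(\zeta)\psi,\ \Pi\big(B\,G(\zeta)\psi-\tfrac12|\nabla\Phi|^2-U\big)\Big).
\end{equation}
Our main result is the following.

\begin{theorem}\label{main}
There is an integer $s_0$ with the following property. For every integer $s\geq s_0$ there are $C,\e_s>0$ such that for each $0<\e<\e_s$ one can find a time
\[
0<t_*\leq C\e^{-2}\log(1/\e)
\]
and a smooth solution of \eqref{EP} on $[0,t_*]$, of volume $4\pi/3$ and symmetric under $\bfx\mapsto-\bfx$, for which
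\[
\|R(0)-1\|_{H^s}+\|\psi(0)\|_{H^s}\leq C\e,\qquad\|R(t_*)-1\|_{H^{s_0}}\geq\e^{-s}.
\]
Moreover $\|R(t)-1\|_{C^3}+\|\psi(t)\|_{C^3}\leq C\e$ on $[0,t_*]$.
\end{theorem}

Letting $s\to\infty$, and choosing $\e$ small in terms of $s$, we obtain:

\begin{corollary}
There is a sequence of smooth irrotational data, converging to the ball at rest in $C^\infty$, such that the free surfaces of the corresponding solutions are not uniformly bounded in $H^{s_0}$.
\end{corollary}

\begin{remark}
The essential point is that $s_0$ does not depend on $s$. Growth of the top-order norm alone is compatible with stability in lower norms, and the global theorems for water waves in \cite{Wu11,GMS} do allow such growth. Theorem \ref{main} excludes stability from $H^s$ to $H^{s'}$ for all $s\geq s'\geq s_0$. The symmetry keeps the center of mass at the origin, so translations play no role.
\end{remark}

\begin{remark}
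In three dimensions, a bound such as that of \cite{BMSW} can therefore outlast the time $\e^{-2}$ by at most a logarithmic factor. We do not prove a matching lower bound, and we do not compute $s_0$. The curvature of our solutions stays bounded up to time $t_*$, and we do not decide whether a singularity forms later.
\end{remark}

We next recall some earlier work. Local well-posedness for free boundary Euler flows under the Taylor sign condition was established in \cite{Wu99,Lin,Lan}, among other papers. The self-gravitating problem is treated in \cite{Nor,LN,BMSW}, and two interacting bodies in \cite{MS}. Small localized water waves exist globally in three dimensions \cite{Wu11,GMS}. For periodic waves, which do not disperse, normal forms give extended lifespans; see \cite{BFP,Zh}.

In the opposite direction, arbitrarily large growth of Sobolev norms was obtained in \cite{CKSTT} for the cubic Schr\"odinger equation on the two-dimensional torus. Growth produced by transport goes back to Koch \cite{Koch} for the Euler equations, and was developed for dispersive equations in \cite{Mas,MM}. The closest result to ours is that of Langella, Maspero, Murgante, and Terracina \cite{LMMT}. They consider two-dimensional periodic gravity waves with a nonzero constant vorticity satisfying a rationality condition. They show that data which are small in a high Sobolev norm can become large in that same norm, on the time scale $\e^{-2}\log(1/\e)$. The idea that two modes of equal frequency create a nonconstant transport term, which then drives a cascade, appears in \cite{MM,LMMT}. The use of second time derivatives to pass from growth of the solution to growth of the surface also appears in \cite{LMMT}, in a different form. In our setting there is no vorticity and no parameter to adjust, and the growth occurs in a fixed norm.

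The proof has three parts. In the first we construct a time-periodic solution $u^\e$ of size $\e$, up to an error $O(\e^\infty)$. Its leading term is an explicit complex spherical harmonic of degree four. The surface particles of $u^\e$ have a Stokes drift $\gamma\e^2X$, where $\gamma=18\sqrt2$ and
\begin{equation}\label{X}
X=\big(x_1(x_3^2-x_2^2),\ x_2(x_1^2-x_3^2),\ x_3(x_2^2-x_1^2)\big).
\end{equation}
At the point $(1,0,0)$ this field stretches along the equator and compresses across it. It is classical that a converging current shortens the waves riding on it \cite{LHS}. Here a short wave with crests parallel to the equator has its frequency multiplied by $e^{\gamma\e^2t}$.

The second part makes this precise for the linearized equation. To make $s_0$ independent of $s$, the wave must be followed from frequency $N$ to frequency $N^{s+1}$, far beyond the Ehrenfest time up to which Egorov's theorem applies. Furthermore $X$ preserves area, so it has no sinks. Almost all of the wave leaves the saddle along the equator and reaches the next saddle, where its frequency drops again. We use an ansatz conormal to the equator, in the spirit of the analysis of wave attractors in \cite{CS}, and cut it off at distance $\e$ from the next saddle. The resulting error is not small, but its frequency is lower than that of the leading part of the wave by a factor $\e^2$. It never catches up, because $X$ stretches nowhere faster than at its saddles. We capture this by an $H^\sigma$ estimate with the sharp rate $\sigma\gamma+O(1)$.

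In the third part we return to the nonlinear equation. As in Grenier's method \cite{Gre}, the accuracy of $u^\e$ absorbs the exponential growth of errors. No quasilinear energy estimate is needed: as long as the surface is not yet large in $H^{s_0}$, interpolation absorbs the loss of derivatives in the quadratic terms.

\subsection{Organization of the paper}
Section \ref{tools} contains notation and three preliminary lemmas. The periodic solution and its drift are the subject of Section \ref{periodic}. In Section \ref{linear} the linearized system is reduced to one complex equation, and in Section \ref{energy} we prove two energy estimates for it. The amplified wave is constructed in Section \ref{wave}, and Theorem \ref{main} is proved in Section \ref{nonlinear}. A list of symbols precedes the references.

\section{Analysis Tools}\label{tools}

Let $\cH_l$ be the space of spherical harmonics of degree $l$, and $\Pi_l$ the projection onto it. Put $\iota f(x)=f(-x)$. We denote by $\cE$ the space of functions with $\iota f=f$ and mean zero, that is, those containing only the degrees $2,4,6,\dots$. For $l\geq2$, the operators $\Lambda$, $\Gamma$, and $A_0$ act on $\cH_l$ as multiplication by $l$, $\frac{2(l-1)}{2l+1}$, and $\omega_l$. For $l=0,1$ they are the identity. Thus $A_0^2=\Lambda\Gamma$. We write $\|f\|_s=\|\Lambda^sf\|_{L^2}$, also for pairs, and $\langle f,g\rangle=\int f\bar g$.

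We use the standard calculus of pseudodifferential operators $\Psi^r$ on $\Sp$ with symbols in $S^r=S^r_{1,0}$; see \cite{Hor,Tay}. Principal symbols are taken modulo $S^{r-1}$, and homogeneous symbols are cut off near the zero section. The operators $\Lambda,\Gamma,A_0$ have principal symbols $|\bxi|,1,|\bxi|^{1/2}$. We write $\bar Qf=\overline{Q\bar f}$ and call $Q$ real if $\bar Q=Q$. By averaging, we fix a quantization $\Op$ that commutes with $O(3)$, sends real symbols to self-adjoint operators, and sends real symbols even in $\bxi$ to real operators. By G\aa rding's inequality, if $\kappa$ ranges over a bounded subset of $S^0$ and $|\kappa|\leq c<c'$, then
\begin{equation}\label{garding}
\|\Op(\kappa)f\|_0\leq c'\|f\|_0+C\|f\|_{-1/2}.
\end{equation}

The constants $C_0,C_1,C_2$, and the exponent in an expression $k^{O(1)}$, are absolute. Other constants may depend on the integer parameters in use, but never on $\e$, which is always taken small in terms of those parameters.

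\begin{lemma}\label{freq}
\begin{enumerate}
\item If $l\geq2$ and $j\geq0$ are integers and $\omega_l=j\omega_4$, then $l=4$ and $j=1$.
\item There is $c>0$ such that for even $l,l'\geq2$ with $|l-l'|\leq4$,
\[
|\omega_l-\omega_{l'}|\leq\omega_4-c,\qquad\omega_l+\omega_{l'}-\omega_4\geq c\sqrt l.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Since $\omega_4^2=8/3$, the equation in (1) reads $3l(l-1)=4j^2(2l+1)$. So $2l+1$ divides $12l(l-1)=3(2l+1)(2l-3)+9$, which forces $l=4$.

For (2), note that $\omega_l^2=l-\frac32+\frac3{4l+2}$ is increasing, and $|\omega_l^2-\omega_{l'}^2|\leq4$. If $l\neq l'$, then $|\omega_l-\omega_{l'}|\leq4/(\omega_2+\omega_4)$. This is less than $\omega_4$ because $\omega_4(\omega_2+\omega_4)=\sqrt{32/15}+8/3>4$. The second inequality follows from $4\omega_2^2=16/5>\omega_4^2$ and $\omega_l\sim\sqrt l$.
\end{proof}

\begin{lemma}\label{smooth}
There is $d$ such that for every integer $s\geq0$, the map $F$ is smooth from a neighborhood of zero in $H^{s+d}$ to $H^s$. The map $\zeta\mapsto G(\zeta)$ is smooth from such a neighborhood to the bounded operators $H^{s+1}\to H^s$.
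\end{lemma}
\begin{proof}
Pull back the Dirichlet problem for $\Phi$ to the unit ball, by a diffeomorphism that is affine in $R$. The coefficients depend smoothly on $R$, and hence so does the solution operator. This takes care of $G$, $B$, and $|\nabla\Phi|^2$; see \cite{BJL} for details.

For the remaining term, the divergence theorem gives
\[
U(\bfx)=-\frac3{8\pi}\int_{\partial\Omega}\frac{(\bfy-\bfx)\cdot\mathbf n}{|\bfy-\bfx|}\,dS(\bfy).
\]
Put $\bfx=R(x)x$ and $\bfy=R(x')x'$. For $R$ near $1$ in $C^1$, the integrand is a smooth function of $x,x',R(x),R(x'),\nabla R(x')$ and of the quotients $\frac{R(x)-R(x')}{|x-x'|}$ and $\frac{x-x'}{|x-x'|}$. A derivative along a rotation field can be taken by rotating $x$ and $x'$ together, which leaves $|x-x'|$ fixed. So $R\mapsto U|_{\partial\Omega}$ is smooth from $C^{j+1}$ to $C^j$ for every $j$.
\end{proof}

The last lemma concerns waves concentrated near the equator. We use the chart
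\[
x=\big(\sqrt{1-y^2}\cos\varphi,\ \sqrt{1-y^2}\sin\varphi,\ y\big),\qquad|\varphi|<\pi,\quad|y|<1,
\]
in which the area element is $d\varphi\,dy$. The dual variables are $(\mu,\xi)$. Fix a cutoff $\chi_0$, compactly supported in the chart and equal to one near the arc $\{|\varphi|\leq\pi/2,\ y=0\}$. Define
\[
I[b]=\chi_0\int_\R e^{iy\xi}b(\varphi,\xi)\,d\xi.
\]

\begin{lemma}\label{packet}
Let $k\geq2$, and suppose that
\begin{equation}\label{amp}
\operatorname{supp}b\subset\{|\varphi|\leq\pi/2,\ k^{7/8}\leq\xi\leq Ck\},\qquad|\partial_\varphi^{j_1}\partial_\xi^{j_2}b|\leq C_{j_1j_2}k^{(5j_1-3j_2)/8}.
\end{equation}
Then omitting $\chi_0$ changes $I[b]$ by $O(k^{-\infty})$, and a smoothing operator maps $I[b]$ to $O(k^{-\infty})$. If $Q\in\Psi^1$ has left symbol $p(\varphi,y,\mu,\xi)$ near the arc, then for every $J$
\[
\|QI[b]-I[Q_Jb]\|_0\leq C_Jk^{3-J/4},\qquad Q_Jb=\sum_{j_1+j_2\leq J}\frac{(i\partial_\xi)^{j_2}}{j_1!\,j_2!}\Big(\partial_\mu^{j_1}\partial_y^{j_2}p(\varphi,0,0,\xi)\,(-i\partial_\varphi)^{j_1}b\Big).
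\]
The estimates are uniform for $Q$ in a bounded set.
\end{lemma}
\begin{proof}
Each integration by parts in $\xi$ gains a factor $(k^{3/8}|y|)^{-1}$. So the integral is $O(k^{-\infty})$, in the Schwartz topology, away from the arc. Since $\xi\geq k^{7/8}$, we also have $\|I[b]\|_{-\sigma}\leq C_\sigma k^{1-7\sigma/8}$ for all $\sigma\geq0$. This proves the first two claims. By pseudolocality it remains to consider, near the arc,
\[
\frac1{2\pi}\iint e^{i(\varphi\mu+y\xi)}p(\varphi,y,\mu,\xi)\,\hat b(\mu,\xi)\,d\mu\,d\xi,
\]
where $\hat b$ is the Fourier transform in $\varphi$.

Expand $p$ in $(\mu,y)$ to order $J$. The Taylor polynomial gives $I[Q_Jb]$. The remainder is a sum of terms $\mu^{j_1}y^{j_2}r$ with $j_1+j_2=J+1$. On the support of $\hat b$,
\[
|\partial_\xi^jr|\leq C(|\mu|+\xi)\xi^{-j_1-j},\qquad|\partial_\xi^j(\mu^{j_1}\hat b)|\leq Ck^{(5j_1-3j)/8}(1+k^{-5/8}|\mu|)^{-3}.
\]
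After $j_2$ integrations by parts in $\xi$, such a term contributes at most $Ck^{3-j_1/4-3j_2/8}$.
\end{proof}

\section{The Approximate Periodic Solution}\label{periodic}

We quote the local theory in the following form. It is Nordgren's theorem \cite{Nor} together with the usual propagation of higher regularity; compare \cite{Lin,Lan}. It will be used only to know that our solutions do not cease to exist before they become large.

\begin{theorem}\label{lwp}
There are $s_1$ and $t_1,\delta_1>0$ such that all smooth data with $\|u(0)\|_{s_1}\leq\delta_1$ generate a unique smooth solution of \eqref{F} on $[0,t_1]$.
\end{theorem}

By uniqueness, data in $\cE\times\cE$ stay in this space, and we work there from now on. We have $F(0)=0$ and $dF(0)(\zeta,\psi)=(\Lambda\psi,-\Gamma\zeta)$; the latter is a special case of Lemma \ref{good} below.

\subsection{Construction of the Solution}
Let $\fj=e^{2\pi i/3}$ and
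\[
Y=(x_1^4+6x_2^2x_3^2)+\fj(x_2^4+6x_3^2x_1^2)+\fj^2(x_3^4+6x_1^2x_2^2).
\]
This polynomial is harmonic, since $1+\fj+\fj^2=0$. With $\mathsf rx=(x_3,x_1,x_2)$ and $\mathsf sx=(x_1,x_3,x_2)$, it satisfies $Y\circ\mathsf r=\fj Y$ and $Y\circ\mathsf s=\bar Y$. Define
\[
u_1(\vartheta,x)=\Big(-\frac4{\omega_4}\Re(e^{i\vartheta}Y),\ \Im(e^{i\vartheta}Y)\Big),\qquad\vartheta\in\R/2\pi\mathbb Z.
\]

\begin{proposition}\label{lindstedt}
There are functions $\nu(\e)=\omega_4+O(\e)$ and $u^\e(\vartheta,x)=\e u_1+O(\e^2)$, smooth in all variables for $0\leq\e\leq\e_0$, such that $u^\e$ has mean zero, is even in each of $x_1,x_2,x_3$, and
\[
\nu\partial_\vartheta u^\e-F(u^\e)=O(\e^\infty)\quad\text{in }C^\infty.
\]
\end{proposition}
\begin{proof}
Let $\cY_\pm$ consist of the real pairs $u=(\zeta,\psi)$ that are trigonometric polynomials in $\vartheta$, are smooth in $x$ with mean zero, are even in each $x_j$, and satisfy
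\[
u(\vartheta,\mathsf rx)=u(\vartheta+2\pi/3,x),\qquad u(-\vartheta,\mathsf sx)=\pm(\zeta,-\psi)(\vartheta,x).
\]
Then $u_1\in\cY_+$. The map $F$ commutes with $O(3)$. Its first component is odd in $\psi$ and its second is even. Hence $\partial_\vartheta$ and all the Taylor coefficients of $F$ at zero map $\cY_+$ into $\cY_-$.

Let $\mathcal A=\omega_4\partial_\vartheta-dF(0)$. On $e^{ij\vartheta}\cH_l$ it acts by a $2\times2$ matrix with determinant $\omega_l^2-j^2\omega_4^2$. By Lemma \ref{freq}, this matrix is invertible unless $l=4$ and $j=\pm1$. For fixed $j$, its inverse grows at most polynomially in $l$.

The harmonic quartics that are even in each variable form a space of dimension three. A basis is given by $x_1^4-6x_1^2x_2^2+x_2^4$ and its cyclic permutations. So the eigenvalue $\fj$ of $\mathsf r$ on this space is simple, with eigenvector $Y$. Write $e^{i\vartheta}Y=Y_1+iY_2$ with $Y_1,Y_2$ real. The exceptional block of $\cY_+$ then consists of the pairs $(pY_1,qY_2)$ with $p,q\in\R$, and that of $\cY_-$ consists of the pairs $(pY_2,qY_1)$. We compute
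\[
\mathcal A(pY_1,qY_2)=(\omega_4p+4q)\Big(-Y_2,\frac{\omega_4}4Y_1\Big),\qquad\partial_\vartheta u_1=\Big(\frac4{\omega_4}Y_2,Y_1\Big).
\]
Therefore $\mathcal Au_1=0$ and $\cY_-=\mathcal A\cY_+\oplus\R\,\partial_\vartheta u_1$.

Now insert the formal series $u=\sum_{j\geq1}\e^ju_j$ and $\nu=\omega_4+\sum_{j\geq1}\e^j\nu_j$ in the equation. At order $j\geq2$ we obtain $\mathcal Au_j+\nu_{j-1}\partial_\vartheta u_1=f_j$, where $f_j\in\cY_-$ depends only on the earlier terms. This can be solved with $u_j\in\cY_+$. Borel's lemma gives the result.
\end{proof}

We fix this family once and for all. From now on $\vartheta=\nu t$ and $T_0=2\pi/\nu$, and in Sections \ref{periodic}--\ref{wave} the quantities $R,\Phi,B,V,G$ refer to $u^\e$.

\subsection{The Stokes Drift}

\begin{proposition}\label{drift}
The flow of $V$ from time $t$ to time $t+T_0$ is
\[
x\mapsto x+\gamma T_0\e^2X(x)+O(\e^3)\quad\text{in }C^\infty,
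\]
uniformly in $t$, where $\gamma=18\sqrt2$ and $X$ is given by \eqref{X}. Moreover
\begin{equation}\label{strain}
|\nabla_eX\cdot e|\leq1\quad\text{for every unit vector $e$ tangent to }\Sp.
\end{equation}
\end{proposition}
\begin{proof}
Let $x(t)$ be a trajectory of $V$, and put $\bfx(t)=R(t,x(t))x(t)$. The first equation in \eqref{F} holds up to $O(\e^\infty)$, so $\dot\bfx=\nabla\Phi(t,\bfx)+O(\e^\infty)$. Expand $\Phi=\e\Phi_1+\e^2\Phi_2+O(\e^3)$. Here $\Phi_1=\Im(e^{i\vartheta}Y)$, and $\Phi_2$ is harmonic in the unit ball, with mean $\Phi_2^0$ in $\vartheta$. Since $\Phi_1$ has mean zero in $\vartheta$, two iterations of the integral equation give
\[
\bfx(t+T_0)-\bfx(t)=T_0\e^2(\nabla\Phi_2^0+W)(x(t))+O(\e^3),\qquad W=-\frac1{2\omega_4}\Im\sum_j\overline{\partial_jY}\,\nabla\partial_jY.
\]

To compute $W$, write $(a,b,c)=(x_1^2,x_2^2,x_3^2)$. Then $\nabla Y=4(x_1P_1,\fj x_2P_2,\fj^2x_3P_3)$, where
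\[
P_1=a+3\fj^2b+3\fj c,\qquad P_2=b+3\fj^2c+3\fj a,\qquad P_3=c+3\fj^2a+3\fj b.
\]
Hence
\begin{align*}
\Im\sum_j\overline{\partial_jY}\,\partial_1\partial_jY&=16x_1\Im\big(2a\bar P_1+6\fj b\bar P_2+6\fj^2c\bar P_3\big)\\
&=48\sqrt3\,x_1\big(a(b-c)+b(b-3c)+c(3b-c)\big)=48\sqrt3\,x_1(b-c)(a+b+c).
\end{align*}
By cyclic symmetry, $W=\gamma X$ on $\Sp$, with $\gamma=24\sqrt3/\omega_4=18\sqrt2$. In particular $W$ is tangent to $\Sp$.

The radial displacement over one period is $R(t,x(t+T_0))-R(t,x(t))=O(\e^3)$. So the normal derivative of $\Phi_2^0$ vanishes, and $\Phi_2^0$ is constant. This proves the expansion. It holds in $C^\infty$ because the flow is smooth in $\e$, $\vartheta$, and $x$.

Finally, $X=\nabla f\times x$ with $f=x_1x_2x_3$. Let $H$ be the Hessian of $f$, and let $e'=x\times e$. Then $\nabla_eX\cdot e=He\cdot e'$, and $2(He\cdot e')^2\leq\operatorname{tr}H^2=2$.
\end{proof}

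The field $V$ commutes with the three coordinate reflections. Thus $V^\varphi$ is even in $y$ and $V^y$ is odd in $y$. The equator is invariant, and its points $\varphi=0,\pm\pi/2$ are fixed. On the equator we write $V_0=V^\varphi$ and $v=\partial_yV^y$. Let $\varphi(t,\alpha)$ be the trajectory with $\varphi(0,\alpha)=\alpha$, and put
\[
\rho(t,\alpha)=\exp\Big(-\int_0^tv(t',\varphi(t',\alpha))\,dt'\Big),\qquad\tau=\gamma\e^2t.
\]

\begin{lemma}\label{equator}
For $|\alpha|\leq\pi/4$ and $0\leq t\leq\e^{-3}$,
\[
|\tan\varphi|\asymp e^\tau|\tan\alpha|,\qquad\partial_\alpha\varphi\asymp\rho\asymp e^\tau\cos^2\varphi,
\]
where $\asymp$ means that the ratio lies between two positive absolute constants.
\end{lemma}
\begin{proof}
On the equator, $X^\varphi=\sin\varphi\cos\varphi$ and $\partial_yX^y=-\cos2\varphi$. Let $\Delta=\gamma T_0\e^2$. The period map fixes $0$ and $\pm\pi/2$, so by Proposition \ref{drift} it moves $\varphi$ by $(\Delta+O(\e^3))\sin\varphi\cos\varphi$. Up to $O(\e^3)$, the increments over one period of
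\[
\log|\tan\varphi|,\qquad\log\partial_\alpha\varphi,\qquad\log\rho,\qquad\tau+\log\cos^2\varphi
\]
are therefore $\Delta$ for the first quantity, and $\Delta\cos2\varphi$ for each of the other three. Within a period all four vary by $O(\e)$. There are $O(\e^{-3})$ periods, and summing gives the result.
\end{proof}

\section{The Linearized Equation}\label{linear}

We begin with Alinhac's good unknown; see \cite{Lan} for the flat case and \cite{BJL} for the sphere. Define
\[
S\eta(x)=\frac3{4\pi}\int_{\Sp}\frac{\eta(x')\,dx'}{|R(x)x-R(x')x'|},\qquad a=\partial_tB+\partial_h\big(\tfrac12|\nabla\Phi|^2+U\big)-(G\psi)\,\partial_h^2\Phi,
\]
where $a$ is evaluated on the boundary. At $\e=0$ we have $a=1$, and on $\cH_l$ we have $G=l$ and $S=3/(2l+1)$.

\begin{lemma}\label{good}
Let $w=(\eta,\dot\psi)$ and $\theta=\Pi(\dot\psi-B\eta)$. The equation $w_t=dF(u^\e)w$ is equivalent to
\begin{equation}\label{lin}
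\eta_t+\dv(V\eta)=G\theta,\qquad\theta_t+\Pi\big(V\cdot\nabla\theta+a\eta-S\eta\big)=0.
\end{equation}
\end{lemma}
\begin{proof}
We denote variations by dots and work modulo constants. The variation $\dot\Phi$ is harmonic with boundary value $\theta$. Incompressibility reads $\partial_hv^h+\dv_xv^x=0$, so the variation of $G\psi$ is
\[
G\theta+\eta\,(\partial_hv^h-\partial_hv^x\cdot\nabla\zeta)-V\cdot\nabla\eta=G\theta-\dv(V\eta).
\]
This is the first equation. For the second, we have on the boundary
\[
\dot B=\partial_h\dot\Phi+\eta\,\partial_h^2\Phi,\qquad\nabla\Phi\cdot\nabla\dot\Phi=(G\psi)\,\partial_h\dot\Phi+V\cdot\nabla\theta,\qquad\dot U=-S\eta.
\]
Varying the second component of $F$ therefore gives
\[
\dot\psi_t=B\eta_t+\eta\,(G\psi)\,\partial_h^2\Phi-V\cdot\nabla\theta-\eta\,\partial_h\big(\tfrac12|\nabla\Phi|^2+U\big)+S\eta.
\]
Subtracting $\partial_t(B\eta)$ completes the proof. We have not used that $u^\e$ solves \eqref{F}.
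\end{proof}

By a \emph{smooth family} we mean an operator in some $\Psi^r$ that depends smoothly on $(\e,\vartheta)$ and commutes with $\iota$. The Dirichlet-Neumann operator $G$ and the single layer potential $S$ are smooth families of orders $1$ and $-1$; see \cite{Tay}. The principal symbol $g$ of $G$ is positive, even in $\bxi$, and homogeneous of degree one. It equals $|\bxi|$ at $\e=0$. Define the real operators
\[
T_1=\Pi\sqrt a\,\Gamma^{1/2},\qquad T_2=\Pi\big(I+\Op(\sqrt{g/|\bxi|}-1)\big)\Lambda^{1/2},\qquad A=A_0+\Op\big(\sqrt{ag}-|\bxi|^{1/2}\big).
\]
The operator $A$ is self-adjoint. For small $\e$, the operators $T_1,T_2$ are invertible on $\cE$, and the inverses are given by smooth families of orders $0$ and $-1/2$. The complex unknown
\[
z=\cZ(t)w:=T_1\eta+iT_2\theta
\]
takes values in $\cE$. The map $\cZ$ is a real-linear bijection, and
\begin{equation}\label{Z}
\|\cZ w\|_\sigma\leq C_\sigma\|w\|_{\sigma+1},\qquad\|w\|_\sigma\leq C_\sigma\|\cZ w\|_\sigma.
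\end{equation}
We write $\cT=\partial_t+V\cdot\nabla$.

\begin{proposition}\label{reduction}
There are smooth families $M_1,M_2\in\Psi^0$, vanishing at $\e=0$, such that
\[
\cL z:=\cT z+iAz-M_1z-M_2\bar z
\]
preserves $\cE$, and $\cL\cZ=\cZ(\partial_t-dF(u^\e))$. The coefficient of $\e$ in each of $V$, $\dv V$, $M_1$, and $M_2$ has the form $e^{i\vartheta}Q^++e^{-i\vartheta}Q^-$. For the last three,
\begin{equation}\label{band}
\Pi_lQ^\pm\Pi_{l'}=0\quad\text{if }|l-l'|>4.
\end{equation}
\end{proposition}
\begin{proof}
Apply $T_1$ and $T_2$ to the two equations in \eqref{lin}. Commutation with $\cT$ preserves the order of an operator, and $\Pi-I$ is smoothing. Both $T_1GT_2^{-1}$ and $T_2(a-S)T_1^{-1}$ have principal symbol $\sqrt{ag}$, so they equal $A$ modulo $\Psi^{-1/2}$. Hence
\[
\cT\Re z=A\Im z,\qquad\cT\Im z=-A\Re z,
\]
up to operators of order zero applied to $\Re z$ and $\Im z$. This defines $M_1$ and $M_2$. At $\e=0$ the equation on $\cE$ is exactly $z_t+iA_0z=0$. So we may subtract from $M_1,M_2$ their values at $\e=0$.

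The same construction applies along any small smooth path in $\cE\times\cE$, and it commutes with rotations and time translations. The coefficient of $\e$ depends only on $u_1$, and depends on it linearly. Replace $Y$ in $u_1$ by an arbitrary element of $\cH_4$. The coefficient of $\e$ is then a rotation-equivariant real-linear function of $e^{i\vartheta}Y$. Split it into its complex-linear and antilinear parts. This gives the stated form, with $Q^+$ linear in $Y$ and $Q^-$ linear in $\bar Y$. The map $Y\otimes f\mapsto\Pi_lQ^+f$ is equivariant from $\cH_4\otimes\cH_{l'}$ to $\cH_l$. It vanishes for $|l-l'|>4$ by the Clebsch-Gordan decomposition, and the same holds for $Q^-$.
\end{proof}

At high frequencies the term containing $\bar z$ can be removed by the standard decoupling argument.

\begin{lemma}\label{decouple}
There are smooth families $K\in\Psi^{-1/2}$ and $\mathsf P=A+iM_1+iM_2\bar K$, and a smoothing family $E$, such that for every function $W$
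\[
\cL(W+K\bar W)=f+K\bar f+E\bar W,\qquad f:=\cT W+i\mathsf PW.
\]
\end{lemma}
\begin{proof}
For any $K\in\Psi^{-1/2}$, direct substitution gives this identity with
\[
E=[\cT,K]+(iA-M_1)K+iK\bar{\mathsf P}-M_2.
\]
For $K=0$ we have $E\in\Psi^0$. Suppose $E\in\Psi^{-r}$ with $r\geq0$. Adding $K'\in\Psi^{-r-1/2}$ to $K$ changes $E$ by $2i\Op(\sqrt{ag})K'$ modulo $\Psi^{-r-1/2}$. So the choice $K'=\frac i2\Op((ag)^{-1/2})E$ lowers the order of $E$ by one half. We iterate and take an asymptotic sum.
\end{proof}

\section{Energy Estimates}\label{energy}

In this section $z$ is smooth with values in $\cE$. The equation $\cL z=f$ is of symmetric hyperbolic type, so smooth data and sources give smooth solutions for all time. The direct energy estimate allows growth at a rate $O(\e)$. We first improve this to $O(\e^2)$ by a normal form correction of the energy.

\begin{proposition}\label{L2}
There are an absolute constant $C_0$ and time-dependent norms $\cN(z)=(1+O(\e))\|z\|_0$ on $\cE$ such that
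\begin{equation}\label{Nineq}
\frac d{dt}\cN(z)\leq C_0\e^2\cN(z)+(1+C\e)\|\cL z\|_0.
\end{equation}
In particular, if $\cL z=0$, then $\|z(t)\|_0\leq2e^{C_0\e^2(t-t')}\|z(t')\|_0$ for $t\geq t'$.
\end{proposition}
\begin{proof}
Let $f=\cL z$, $Q_1=\dv V+2M_1$, and $Q_2=2M_2$. Then
\[
\frac d{dt}\|z\|_0^2=\Re\langle Q_1z,z\rangle+\Re\langle Q_2\bar z,z\rangle+2\Re\langle f,z\rangle.
\]
By Proposition \ref{reduction}, $Q_j=\e\sum_\pm e^{\pm i\vartheta}Q_j^\pm+O(\e^2)$ in $\Psi^0$, and the $Q_j^\pm$ satisfy \eqref{band}. We solve on $\cE$ the equations
\begin{equation}\label{hom}
i\big(\pm\omega_4D_1^\pm+[A_0,D_1^\pm]\big)=Q_1^\pm,\qquad i\big(\pm\omega_4D_2^\pm+A_0D_2^\pm+D_2^\pm A_0\big)=Q_2^\pm.
\end{equation}
Write $\omega=\pm\omega_4$, drop the superscript, and set
\[
D_1=\frac{Q_1}{i\omega}-\frac{[A_0,Q_1]}{i\omega^2}+D_1',\qquad D_2=\frac1{2i}A_0^{-1}Q_2+D_2'.
\]
Then $D_1'$ and $D_2'$ must solve \eqref{hom} with new right hand sides. These satisfy \eqref{band}, and they lie in $\Psi^{-1}$ and $\Psi^{-1/2}$ respectively. We define the blocks $\Pi_lD_j'\Pi_{l'}$ by dividing by $i(\omega+\omega_l-\omega_{l'})$ for $j=1$, and by $i(\omega+\omega_l+\omega_{l'})$ for $j=2$. By Lemma \ref{freq}, these blocks have norm $O(1/l)$. They vanish for $|l-l'|>4$. So $D_j'$ maps $H^\sigma$ to $H^{\sigma+1}$ for every $\sigma$. In addition, $D_1-D_1'\in\Psi^0$ and $D_2-D_2'\in\Psi^{-1/2}$.

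Define
\[
\cN(z)^2=\|z\|_0^2-\e\Re\sum_\pm e^{\pm i\vartheta}\big(\langle D_1^\pm z,z\rangle+\langle D_2^\pm\bar z,z\rangle\big).
\]
To differentiate the correction, write the equation as
\[
z_t=-iA_0z-Mz+M_2\bar z+f,\qquad M=V\cdot\nabla+i(A-A_0)-M_1.
\]
By \eqref{hom} and $\nu=\omega_4+O(\e)$, the contributions of $-iA_0z$ and of $\partial_te^{\pm i\vartheta}$ cancel the terms of order $\e$ in $\frac d{dt}\|z\|_0^2$. The term $M_2\bar z$ contributes $O(\e^2)\|z\|_0^2$, and $f$ contributes $O(\e)\|f\|_0\|z\|_0$. The term $Mz$ gives $\e$ times the forms associated with
\[
D_1M+M^*D_1,\qquad D_2\bar M+M^*D_2.
\]
We claim that these operators are $O(\e)$ on $L^2$. For the parts $D_j'$ this is clear, because $M=O(\e)$ in $\Psi^1$. For the pseudodifferential part of $D_1$, use that $M+M^*$ and the commutator with $M$ are $O(\e)$ in $\Psi^0$. The pseudodifferential part of $D_2$ has order $-1/2$. Here we use that $\bar M-V\cdot\nabla$ and $M^*+V\cdot\nabla$ are $O(\e)$ in $\Psi^{1/2}$, so that only a commutator with $V\cdot\nabla$ remains. This proves \eqref{Nineq}.
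\end{proof}

In the next estimate the coefficient of $\sigma$ in the exponent is exactly the stretching rate at the saddles. This is essential in Section \ref{wave}.

\begin{proposition}\label{Hsigma}
Let $\sigma\geq1$, and let $\e$ be small in terms of $\sigma$. If $\cL z=0$ and $t\geq t'$, then
\[
\|z(t)\|_\sigma\leq C_\sigma e^{(\sigma\gamma+C_0+3)\e^2(t-t')}\big(\|z(t')\|_\sigma+\e^{-4\sigma}\|z(t')\|_0\big).
\]
\end{proposition}
\begin{proof}
Given $(t,x,\bxi)$, let $\bxi(\cdot)$ be the covector transported by the flow of $V$, with $\bxi(t)=\bxi$. Define
\[
\log\Xi(t,x,\bxi)=\frac1{T_0}\int_t^{t+T_0}\log|\bxi(t'')|\,dt''.
\]
The symbol $\Xi$ is periodic in $t$, even and homogeneous of degree one in $\bxi$, and equal to $(1+O(\e))|\bxi|$. Its derivative along the flow is $\e^2\kappa\Xi$, where
\[
\kappa=\frac1{\e^2T_0}\log\frac{|\bxi(t+T_0)|}{|\bxi(t)|}.
\]
By Proposition \ref{drift}, $\kappa$ is bounded in $S^0$, and \eqref{strain} gives $|\kappa|\leq\gamma+C\e$.

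Let $z_\sigma=\Pi\Op(\Xi^\sigma)z$. The operator $\Pi\Op(\Xi^\sigma)$ is real, and its commutator with $\cT$ has principal symbol $\sigma\e^2\kappa\Xi^\sigma$. Its commutators with $A,M_1,M_2$ have order at most $\sigma-1/2$. So \eqref{garding} gives
\[
\|\cL z_\sigma\|_0\leq(\sigma\gamma+1)\e^2\|z_\sigma\|_0+C_\sigma\|z\|_{\sigma-1/2}.
\]
By ellipticity, $\|z\|_\sigma\leq C_\sigma(\|z_\sigma\|_0+\|z\|_0)$. By interpolation, the last term above is therefore at most $\e^2\|z_\sigma\|_0+C_\sigma\e^{2-4\sigma}\|z\|_0$. Now \eqref{Nineq} yields
\[
\frac d{dt}\cN(z_\sigma)\leq(\sigma\gamma+C_0+3)\e^2\cN(z_\sigma)+C_\sigma\e^{2-4\sigma}\|z\|_0.
\]
We conclude by Gronwall's inequality and Proposition \ref{L2}.
\end{proof}

\section{The Amplified Wave}\label{wave}

The goal of this section is the following result. It provides a solution that starts at frequency $N$ and later has a component of polynomial size at frequency $N^{s+1}$.

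\begin{proposition}\label{amplify}
There is an absolute constant $C_1$ with the following property. For every integer $s\geq1$ there is an integer $n\geq3$ such that, for small $\e$ and
\[
N=\e^{-n},\qquad k_*=N^{s+1},\qquad T=\frac{sn}\gamma\,\e^{-2}\log(1/\e),
\]
there are a smooth solution of $\cL z=0$ in $\cE$ and a function $\phi$ with
\[
\|z(0)\|_s\leq Ck_*,\qquad|\langle z(T),\phi\rangle|\geq k_*^{-C_1},\qquad\|\phi\|_{-\sigma}\leq C_\sigma k_*^{-\sigma}\quad\text{for all }\sigma\geq0.
\]
\end{proposition}

We put $k=k(t)=Ne^\tau$, so that $k(T)=k_*$. The parameters will be chosen in the following order: the order $J\geq2$ of the expansion, then $n$, then a Sobolev index $\sigma$, and finally $\e$. Until $n$ is chosen, $N\geq\e^{-3}$ is arbitrary.

\subsection{A Class of Amplitudes}
We use Lagrangian variables $(\alpha,\lambda)$, related to $(\varphi,\xi)$ by
\[
\varphi=\varphi(t,\alpha),\qquad\xi=\lambda\rho(t,\alpha).
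\]
We work on the set
\[
\mathcal D=\big\{(t,\alpha,\lambda):\ 0\leq t\leq\e^{-3},\quad|\alpha|\leq\pi/4,\quad e^\tau|\tan\alpha|\leq\e^{-1},\quad N\leq\lambda\leq2N\big\}.
\]
If $(t,\alpha,\lambda)\in\mathcal D$, then $(t',\alpha,\lambda)\in\mathcal D$ for $0\leq t'\leq t$. Let $Z_1=e^{-\tau}\partial_\alpha$ and $Z_2=\lambda\partial_\lambda$. By Lemma \ref{equator}, on $\mathcal D$ we have
\begin{equation}\label{size}
\cos\varphi\geq c\e,\qquad Z_1\varphi\asymp\xi/k\asymp\cos^2\varphi.
\end{equation}

We call a function $f$ on $\mathcal D$ \emph{moderate} if there is $L$ such that
\[
|Z_1^{j_1}Z_2^{j_2}f|\leq C_{j_1j_2}\e^{-L(1+j_1+j_2)}\quad\text{for all }j_1,j_2,
\]
with $L$ and $C_{j_1j_2}$ independent of $\e$ and $N$. This class is closed under sums, products, and the derivatives $Z_1,Z_2$. It is closed under $\int_0^tdt'$, because $Z_1(t)=e^{-(\tau-\tau')}Z_1(t')$ with $\tau'=\gamma\e^2t'\leq\tau$. If $f$ is moderate and $|f|\leq C\log(1/\e)$, then $e^f$ is moderate.

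\begin{lemma}\label{moderate}
The function $\varphi$ and all real powers of $Z_1\varphi$ and $\xi/k$ are moderate. If $p(t,\varphi,\xi)$ is bounded in $S^r$, then $k^{-r}p$ is moderate. The operators $\partial_\varphi$ and $k\partial_\xi$ are combinations of $Z_1,Z_2$ with moderate coefficients.
\end{lemma}
\begin{proof}
We have $Z_1\varphi=e^q$, where $q=-\tau+\int_0^t\partial_\varphi V_0(t',\varphi(t',\alpha))\,dt'$, and $e^q\leq C$ by \eqref{size}. Suppose $|Z_1^j\varphi|\leq C_j\e^{-3(j-1)}$ for $1\leq j\leq j_0$. The chain rule and integration in time give $|Z_1^jq|\leq C_j\e^{-3j}$ in the same range. Hence $|Z_1^{j_0+1}\varphi|=|Z_1^{j_0}e^q|\leq C\e^{-3j_0}$. By induction, $\varphi$ and $q$ are moderate.

It follows that $\log(\xi/k)=\log(\lambda/N)-\tau-\int_0^tv\,dt'$ is moderate. By \eqref{size}, both $q$ and $\log(\xi/k)$ are $O(\log(1/\e))$, which gives the claim about powers. Next, $\xi^{-r}p$ is a function of $(\varphi,\log\xi)$ with bounded derivatives, so it is moderate. Finally,
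\[
\partial_\varphi=(Z_1\varphi)^{-1}\big(Z_1-(Z_1\log\rho)Z_2\big),\qquad k\partial_\xi=(k/\xi)Z_2.\qedhere
\]
\end{proof}

\subsection{The Approximate Wave}
We apply Lemma \ref{packet} to $Q=V\cdot\nabla+i\mathsf P$, with $\mathsf P$ from Lemma \ref{decouple}. Modulo $S^{-1/2}$, its left symbol is
\begin{equation}\label{symbol}
i(V^\varphi\mu+V^y\xi)+i\sqrt{ag}-m_1,
\end{equation}
where $m_1$ is the symbol of $M_1$. At $y=\mu=0$ and for $\xi>0$, we write $\sqrt{ag}=c_0(t,\varphi)\sqrt\xi$. Define the phase
\[
\Theta(t,\alpha,\lambda)=\int_0^t\big(c_0\sqrt\xi+i(v+m_1)\big)\,dt'.
\]
The integral is taken at fixed $(\alpha,\lambda)$, and $m_1$ is evaluated at $y=\mu=0$. By Lemma \ref{moderate}, $k^{-1/2}\Theta$ is moderate. Consequently
\begin{equation}\label{conj}
e^{i\Theta}\circ k^{-1/2}\partial_\varphi\circ e^{-i\Theta}\qquad\text{and}\qquad e^{i\Theta}\circ k^{1/2}\partial_\xi\circ e^{-i\Theta}
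\end{equation}
are first order differential operators in $Z_1,Z_2$ with moderate coefficients.

We also need the size of $e^{-i\Theta}$. By Proposition \ref{reduction}, $v+m_1=\e p+O(\e^2)$, where $p(\vartheta,\varphi,\xi)\in S^0$ has mean zero in $\vartheta$. Over one period, $\varphi$ and $\log\xi$ change by $O(\e)$. So each full period contributes $O(\e^2)$ to $\Im\Theta$, and
\begin{equation}\label{ImTheta}
|\Im\Theta|\leq C(1+\tau)\quad\text{with $C$ absolute.}
\end{equation}

\begin{lemma}\label{transport}
There is a differential operator $\cR$ in $Z_1,Z_2$, with moderate coefficients, such that
\[
e^{i\Theta}\big(\partial_t|_{\varphi,\xi}+Q_J\big)e^{-i\Theta}=\partial_t|_{\alpha,\lambda}+N^{-1/2}\cR.
\]
\end{lemma}
\begin{proof}
Consider a part of the symbol of order $r$, and its term with indices $(j_1,j_2)$ in $Q_J$. By Lemma \ref{moderate} and \eqref{conj}, after conjugation this term is $k^{r-(j_1+j_2)/2}$ times an operator with moderate coefficients. Since $k^{-1/2}=N^{-1/2}e^{-\tau/2}$, it can be put in $N^{-1/2}\cR$ whenever $j_1+j_2\geq2r+1$.

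We list the other terms, using \eqref{symbol}. For the transport part, $V^\varphi$ is even and $V^y$ is odd in $y$. So the terms with $j_1+j_2\leq2$ reduce to $V_0\partial_\varphi b-\partial_\xi(v\xi b)$. The symbol $\sqrt{ag}$ is even in $(\mu,\xi)$ and invariant under the reflection $(y,\xi)\mapsto(-y,-\xi)$. It is therefore invariant under $(y,\mu)\mapsto(-y,-\mu)$, and its terms with $j_1+j_2=1$ vanish. What remains is the operator
\[
\partial_t+V_0\partial_\varphi-v\xi\partial_\xi+ic_0\sqrt\xi-v-m_1=\partial_t|_{\alpha,\lambda}+i\,\partial_t\Theta.\qedhere
\]
\end{proof}

Choose cutoffs $\chi_1\in C_c^\infty(-\pi/4,\pi/4)$ and $\chi_2\in C_c^\infty(1,2)$ with values in $[0,1]$. We take them equal to one on $[-\pi/8,\pi/8]$ and $[5/4,7/4]$ respectively. Define
\[
\beta_0=\chi_1(\alpha)\chi_2(\lambda/N),\qquad\beta_{j+1}=-\int_0^t\cR\beta_j\,dt',\qquad\beta=\sum_{j<J}N^{-j/2}\beta_j.
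\]
These functions are moderate, and they are supported in the support of $\beta_0$. The cutoff $\chi=\chi_1(\e e^\tau\tan\alpha)$ and its time derivative are also moderate. Set
\[
b=e^{-i\Theta}\chi\beta,\qquad W=I[b].
\]
By Lemma \ref{transport},
\begin{equation}\label{residual}
(\partial_t+Q_J)b=N^{-J/2}e^{-i\Theta}\chi\cR\beta_{J-1}+e^{-i\Theta}\beta_*,\qquad\beta_*=(\partial_t\chi)\beta+N^{-1/2}[\cR,\chi]\beta.
\end{equation}
On the support of $\beta_*$ we have $e^\tau|\tan\alpha|\geq c\e^{-1}$. Hence $\cos\varphi\leq C\e$ there, and by \eqref{size}
\begin{equation}\label{lag}
\xi\leq C\e^2k\quad\text{on }\operatorname{supp}\beta_*.
\end{equation}

We now choose $n$. Apply the operators \eqref{conj} a total of $j$ times to a moderate function. The result is a sum of products of at most $j+1$ moderate functions, taken from a fixed finite set and carrying at most $j$ derivatives in all. So there is an integer $L=L(J)$, independent of $N$, such that $|\beta_j|\leq C\e^{-L}$ for $j<J$, and
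\[
|\partial_\varphi^{j_1}\partial_\xi^{j_2}(e^{-i\Theta}\beta')|\leq C_{j_1j_2}e^{\Im\Theta}\e^{-L(1+j_1+j_2)}k^{(j_1-j_2)/2}
\]
for $\beta'=\chi\beta$, $\chi\cR\beta_{J-1}$, and $\beta_*$. We take
\[
n=8L+24,\qquad N=\e^{-n}.
\]
Then $\e^{-L-3}=N^{1/8}\leq k^{1/8}$. In view of \eqref{size} and \eqref{ImTheta}, all three amplitudes $e^{-i\Theta}\beta'$ satisfy \eqref{amp} after division by $k^{O(1)}$. Note also that $T\leq\e^{-3}$ for small $\e$.

Define
\[
z_{\rm app}=\Pi(1+\iota)(W+K\bar W).
\]
This function takes values in $\cE$. Combine Lemmas \ref{packet} and \ref{decouple} with \eqref{residual}, recalling that $\Pi-I$ is smoothing. We obtain $\cL z_{\rm app}=f_1+f_2$, where
\[
f_2=\Pi(1+\iota)(f_*+K\bar f_*),\qquad f_*=I[e^{-i\Theta}\beta_*],
\]
and, for all integers $\sigma\geq0$,
\begin{equation}\label{errors}
\|f_1\|_0\leq Ck^{O(1)}N^{-J/4},\qquad\|f_2\|_\sigma\leq C_\sigma k^{O(1)}(\e^2k)^\sigma.
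\end{equation}
The second bound holds because each $y$ derivative of $f_*$ costs at most $C\e^2k$, by \eqref{lag}, and each $\varphi$ derivative costs $k^{5/8}\leq\e^2k$.

\subsection{Proof of Proposition \ref{amplify}}
Let $z$ solve $\cL z=0$ with $z(0)=z_{\rm app}(0)$. At $t=0$ we have $b=\chi_1(\varphi)\chi_2(\xi/N)$. Hence $\|z(0)\|_s\leq CN^{s+1}=Ck_*$.

By Duhamel's formula, $z(T)-z_{\rm app}(T)=e_1+e_2$, where $e_j$ is generated by $-f_j$. We estimate $e_1$ with Proposition \ref{L2} and $e_2$ with Proposition \ref{Hsigma}. We use \eqref{errors} together with
\[
k(t)e^{\gamma\e^2(T-t)}=k_*,\qquad\e^{-4}\leq\e^2k(t),\qquad Te^{(C_0+3)\e^2T}\leq k_*^{O(1)}.
\]
The result is
\begin{equation}\label{e12}
\|e_1\|_0\leq Ck_*^{O(1)}N^{-J/4},\qquad\|e_2\|_\sigma\leq C_\sigma k_*^{O(1)}(\e^2k_*)^\sigma.
\end{equation}

From now on $t=T$. Put
\[
\mathsf n^2=2\pi\iint\chi_1(\varphi)^2|b|^2\,d\varphi\,d\xi,\qquad\phi=\mathsf n^{-1}I[\chi_1(\varphi)b].
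\]
On the support of $\chi_1(\varphi)b$ we have $\xi\asymp k_*$. By Plancherel's theorem, $\|\phi\|_{-\sigma}\leq C_\sigma k_*^{-\sigma}$.

If $|\varphi|\leq\pi/8$, then $|\alpha|\leq Ce^{-\tau}$, so that $\chi=\chi_1(\alpha)=1$. If in addition $\lambda/N\in[5/4,7/4]$, then $|\beta-1|\leq CN^{-1/2}\e^{-L}\leq1/2$. This region has measure at least $ck_*$ in $(\varphi,\xi)$. So \eqref{ImTheta} gives $\mathsf n\geq k_*^{-C_1+1}$ for an absolute constant $C_1$.

We now pair the terms of $z_{\rm app}$ with $\phi$. By Plancherel's theorem and $\chi_1\geq\chi_1^2$,
\[
\Re\langle W,\phi\rangle\geq\mathsf n-O(k_*^{-\infty}).
\]
By Lemma \ref{packet}, $\bar KW=I[b']+O(k_*^{O(1)-J/4})$, where $b'$ is supported in $\xi>0$. So $K\bar W$ has only negative frequencies in $y$, up to this error, and $\langle K\bar W,\phi\rangle=O(k_*^{O(1)-J/4})$. The supports of $\iota W$ and $\phi$ are a fixed distance apart. Hence the terms containing $\iota$ contribute $O(k_*^{-\infty})$, as does $\Pi-I$. Together with \eqref{e12}, this gives
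\[
|\langle z(T),\phi\rangle|\geq k_*^{-C_1+1}-Ck_*^{O(1)}N^{-J/4}-C_\sigma k_*^{O(1)}\e^{2\sigma}.
\]

The exponents $O(1)$ are absolute and $k_*=N^{s+1}$. So if $J$ is a large absolute multiple of $s+1$, the second term is $o(k_*^{-C_1})$. This choice of $J$ fixes $n$. We then choose $\sigma$ so large that the third term is $o(k_*^{-C_1})$ as well, and finally take $\e$ small. \qed

\section{Nonlinear Instability}\label{nonlinear}

In this section we prove Theorem \ref{main}.

\subsection{The Initial Data}
Increase the integer $s_1$ of Theorem \ref{lwp} so that $s_1\geq2d+5$, with $d$ as in Lemma \ref{smooth}. Let $C_2$ be an integer with $C_2\geq C_1+C_0/\gamma$, and define
\[
m=100(C_2+s_1),\qquad s_0=2m+2.
\]
These numbers are absolute. Given $s\geq s_0$, take $k_*$, $T$, $z$, and $\phi$ from Proposition \ref{amplify}, and let $\delta=k_*^{-m/2}$. Then $\delta$ is a fixed power of $\e$, and
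\begin{equation}\label{param}
T\leq k_*,\qquad e^{C_0\e^2T}\leq k_*^{C_2},\qquad k_*^{C_2+3}\leq\delta^{-1/20}.
\end{equation}

Let $u=(\zeta,\psi)$ be the solution of \eqref{F} with the smooth data
\[
u(0)=u^\e(0)+\delta\,\cZ(0)^{-1}z(0),
\]
and put $w=u-u^\e$. By \eqref{Z}, $\|w(0)\|_s\leq C\delta k_*$. In particular $\|u(0)\|_s\leq C\e$.

\subsection{Completion of the Proof}
Let $t_*$ be the supremum of the times $t\leq T$ such that $u$ is smooth on $[0,t]$ and satisfies there
\begin{equation}\label{boot}
\|\zeta\|_{s_0}\leq k_*,\qquad\|w\|_{s_1}\leq\delta^{3/4}.
\end{equation}
Both inequalities are strict at $t=0$. The second one gives $\|u\|_{s_1}\leq C\e$. By Theorem \ref{lwp}, $t_*>0$ and the solution extends smoothly beyond $t_*$. All the estimates below are on $[0,t_*]$.

\subsubsection*{Step 1} We compare $w$ with the linear solution. By Lemma \ref{smooth}, Proposition \ref{lindstedt}, and \eqref{boot},
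\[
\|w_t-dF(u^\e)w\|_1\leq C\|w\|_{s_1}^2+O(\e^\infty)\leq C\delta^{3/2}.
\]
Hence $\|\cL(\cZ w-\delta z)\|_0\leq C\delta^{3/2}$, and $\cZ w-\delta z$ vanishes at $t=0$. Proposition \ref{L2} and \eqref{param} give
\begin{equation}\label{close}
\|\cZ w-\delta z\|_0\leq\delta^{5/4},\qquad\|w\|_0\leq C\delta k_*^{C_2+1}\leq\delta^{9/10}.
\end{equation}

\subsubsection*{Step 2} We show that the bound on the surface in \eqref{boot} implies
\begin{equation}\label{wm}
\|w\|_m\leq Ck_*.
\end{equation}
Only $\psi$ needs to be estimated. Since $u_{tt}=dF(u)F(u)$ and $\|u\|_{s_1}\leq C\e$, Lemma \ref{smooth} gives $\|\zeta_{tt}\|_0\leq C$. It also gives $\|\zeta_t(0)\|_{m+1}\leq C$.

Fix a degree $l$, and let $t_l=l^{-m-1}$. If $t\geq t_l$, compare $\Pi_l\zeta_t(t)$ with the backward difference quotient of step $t_l$. If $t<t_l$, compare it with $\Pi_l\zeta_t(0)$. In both cases
\[
\|\Pi_l\zeta_t(t)\|_0\leq\|\Pi_l\zeta_t(0)\|_0+\frac2{t_l}\sup\|\Pi_l\zeta\|_0+t_l\sup\|\zeta_{tt}\|_0\leq Ck_*\,l^{-m-1},
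\]
where we used $s_0=2m+2$. Summing over $l$, we find $\|\zeta_t\|_m\leq Ck_*$.

Next, $m+d\leq\frac23s_0$. Interpolation between \eqref{boot} and \eqref{close} therefore gives
\[
\|\zeta\|_{m+d}\leq C\e+C\delta^{3/10}k_*=o(1).
\]
By Lemma \ref{smooth}, $\|(G(\zeta)-\Lambda)\psi\|_m\leq\frac12\|\psi\|_{m+1}$. Since $G(\zeta)\psi=\zeta_t$, we get $\|\psi\|_{m+1}\leq2\|\zeta_t\|_m$. This proves \eqref{wm}.

\subsubsection*{Step 3} We show that the second inequality in \eqref{boot} is strict. Since $s_1\leq m/100$, interpolation between \eqref{close} and \eqref{wm} gives
\[
\|w\|_{s_1}\leq C\delta^{\frac9{10}\cdot\frac{99}{100}}k_*\leq\delta^{4/5}.
\]

\subsubsection*{Step 4} We show that $t_*<T$. Suppose that $t_*=T$. By Proposition \ref{amplify}, \eqref{close}, and \eqref{param},
\[
|\langle\cZ w(T),\phi\rangle|\geq\delta k_*^{-C_1}-C\delta^{5/4}\geq\delta^{11/10}.
\]
On the other hand, by \eqref{Z} and \eqref{wm},
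\[
|\langle\cZ w(T),\phi\rangle|\leq C\|w(T)\|_m\|\phi\|_{-(m-1)}\leq Ck_*^{2-m}=Ck_*^2\delta^2\leq C\delta^{39/20}.
\]
These two bounds are incompatible for small $\e$.

\medskip
By Steps 3 and 4, equality holds in the first part of \eqref{boot} at time $t_*$. Thus
\[
\|\zeta(t_*)\|_{s_0}=k_*\geq\e^{-s-1},\qquad t_*<T=C\e^{-2}\log(1/\e).
\]
We have $\zeta=(R^3-1)/3$, and $R$ is uniformly close to $1$. So the Moser estimates show that the norms of $\zeta$ and $R-1$ are comparable in $H^s$, in $H^{s_0}$, and in $H^{s_1}$. Since $H^{s_1}\subset C^3$, all the assertions of Theorem \ref{main} follow for small $\e$. \qed

\section*{Notations}
The symbols used most often are listed below.
\begin{align*}
&u=(\zeta,\psi),\quad\zeta=(R^3-1)/3,\quad V=r^{-2}\nabla_x\Phi|_{\partial\Omega},\quad B=\partial_h\Phi|_{\partial\Omega},\quad\cT=\partial_t+V\cdot\nabla.\\
&\Lambda=l,\quad\Gamma=\tfrac{2(l-1)}{2l+1},\quad A_0=\omega_l\quad\text{on }\cH_l,\ l\geq2;\qquad\cE=\text{even functions of mean zero}.\\
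&\vartheta=\nu t,\quad T_0=2\pi/\nu,\quad\gamma=18\sqrt2,\quad\tau=\gamma\e^2t.\\
&z=\cZ w=T_1\eta+iT_2\theta,\quad\cL z=\cT z+iAz-M_1z-M_2\bar z.\\
&N=\e^{-n},\quad k=Ne^\tau,\quad k_*=k(T)=N^{s+1},\quad\delta=k_*^{-m/2},\quad s_0=2m+2.
\end{align*}

\begin{thebibliography}{99}
\bibitem{BJL} P. Baldi, V. Julin, and D. A. La Manna, \emph{Liquid drop with capillarity and rotating traveling waves}, arXiv:2408.02333.
\bibitem{BFP} M. Berti, R. Feola, and F. Pusateri, \emph{Birkhoff normal form and long time existence for periodic gravity water waves}, Comm. Pure Appl. Math. 76 (2023).
\bibitem{BMSW} L. Bieri, S. Miao, S. Shahshahani, and S. Wu, \emph{On the motion of a self-gravitating incompressible fluid with free boundary}, Comm. Math. Phys. 355 (2017), 161--243.
\bibitem{CS} Y. Colin de Verdi\`ere and L. Saint-Raymond, \emph{Attractors for two-dimensional waves with homogeneous Hamiltonians of degree 0}, Comm. Pure Appl. Math. 73 (2020).
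\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, and T. Tao, \emph{Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation}, Invent. Math. 181 (2010).
\bibitem{GMS} P. Germain, N. Masmoudi, and J. Shatah, \emph{Global solutions for the gravity water waves equation in dimension 3}, Ann. of Math. 175 (2012).
\bibitem{Gre} E. Grenier, \emph{On the nonlinear instability of Euler and Prandtl equations}, Comm. Pure Appl. Math. 53 (2000).
\bibitem{Hor} L. H\"ormander, \emph{The Analysis of Linear Partial Differential Operators III}, Springer, 1985.
\bibitem{Koch} H. Koch, \emph{Transport and instability for perfect fluids}, Math. Ann. 323 (2002).
\bibitem{LMMT} B. Langella, A. Maspero, F. Murgante, and S. Terracina, \emph{Transfer of energy for pure-gravity water waves with constant vorticity}, arXiv:2604.08343.
\bibitem{Lan} D. Lannes, \emph{Well-posedness of the water-waves equations}, J. Amer. Math. Soc. 18 (2005).
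\bibitem{Lin} H. Lindblad, \emph{Well-posedness for the motion of an incompressible liquid with free surface boundary}, Ann. of Math. 162 (2005), 109--194.
\bibitem{LN} H. Lindblad and K. H. Nordgren, \emph{A priori estimates for the motion of a self-gravitating incompressible liquid with free surface boundary}, J. Hyperbolic Differ. Equ. 6 (2009).
\bibitem{LHS} M. S. Longuet-Higgins and R. W. Stewart, \emph{The changes in amplitude of short gravity waves on steady non-uniform currents}, J. Fluid Mech. 10 (1961).
\bibitem{Mas} A. Maspero, \emph{Growth of Sobolev norms in linear Schr\"odinger equations as a dispersive phenomenon}, arXiv:2101.09055.
\bibitem{MM} A. Maspero and F. Murgante, \emph{One dimensional energy cascades in a fractional quasilinear NLS}, arXiv:2408.01097.
\bibitem{MS} S. Miao and S. Shahshahani, \emph{On tidal energy in Newtonian two-body motion}, arXiv:1708.04307.
\bibitem{Nor} K. H. Nordgren, \emph{Well-posedness for the equations of motion of an inviscid, incompressible, self-gravitating fluid with free boundary}, Ph.D. thesis, University of California, San Diego, 2008.
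\bibitem{Tay} M. E. Taylor, \emph{Partial Differential Equations II}, second edition, Springer, 2011.
\bibitem{Kel} W. Thomson, \emph{Dynamical problems regarding elastic spheroidal shells and spheroids of incompressible liquid}, Philos. Trans. Roy. Soc. London 153 (1863).
\bibitem{Wu99} S. Wu, \emph{Well-posedness in Sobolev spaces of the full water wave problem in 3-D}, J. Amer. Math. Soc. 12 (1999).
\bibitem{Wu11} S. Wu, \emph{Global wellposedness of the 3-D full water wave problem}, Invent. Math. 184 (2011).
\bibitem{Zh} F. Zheng, \emph{Long-term regularity of 3D gravity water waves}, arXiv:1910.01912.
\end{thebibliography}

\end{document}
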